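\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\N{{\mathbf N}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\cC{\mathcal{C}}
\def\cO{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The stability threshold of a general Fano hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stability threshold $\delta(X)$ of a Fano manifold detects K-stability, but its exact value is rarely known beyond low dimensions when the automorphism group is finite. In this paper, we compute it for a general hypersurface $X\subseteq \P^{n+1}$ of any degree $3\leq d\leq n$, once $n$ exceeds an absolute constant:
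\[\delta(X)=\frac{n(n+1)}{(n+2-d)\left(n+1+\frac12+\dots+\frac1{d-1}\right)}.\]
Moreover, the divisors which compute $\delta(X)$ are exactly the blow-ups of points.

The main tool is a linearization theorem, valid in every dimension. It bounds the expected vanishing order along an arbitrary divisor over $X$ by Chow weights of the cones of osculating lines at a single point.
\end{abstract}

\maketitle

\section{Introduction}
The stability threshold, or $\delta$-invariant, of a Fano manifold $X$ was introduced by Fujita and Odaka \cite{FO}. By their work and that of Blum and Jonsson \cite{BJ}, the variety $X$ is K-semistable exactly when $\delta(X)\geq 1$, and uniformly K-stable exactly when $\delta(X)>1$. The value itself also has an analytic meaning: K.~Zhang \cite{Zhang} proved that it is the optimal exponent in the Moser--Trudinger inequality on $X$.

It is therefore natural to ask for the value of $\delta(X)$ when $X$ is a Fano hypersurface. The difficulty is that $\delta(X)$ is an infimum over all divisors over $X$, and in degree at least three there is no continuous symmetry with which to reduce the problem. For cubic surfaces, estimates were given by Park and Won \cite{PW} and by Cheltsov and Zhang \cite{CZ}, and the exact values were found by Abban and Zhuang \cite{AZ1}. In higher dimension, the results we know of are inequalities. A general Fano hypersurface of degree at least three is K-stable (see \cite{Zhuang}). Abban and Zhuang gave lower bounds which prove the K-stability of all smooth hypersurfaces of index two \cite{AZ1}, and of index $r\geq 3$ and dimension at least $r^3$ \cite{AZ2}. For recent work on quartics and on complete intersections, see \cite{LiuXu} and \cite{CDG}.

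We determine the exact value for a general hypersurface of large dimension and of any index at least two. Throughout, we write
\[ H_d=1+\frac12+\dots+\frac1{d-1}.\]

\begin{thm}\label{thm-Main}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$ and $3\leq d\leq n$, and let $X\subseteq \P^{n+1}$ be a general complex hypersurface of degree $d$. Then
\[\delta(X)=\frac{n(n+1)}{(n+2-d)(n+H_d)}.\]
A prime divisor over $X$ computes $\delta(X)$ if and only if it is the exceptional divisor of the blow-up of a point of $X$.
\end{thm}

The stability threshold is lower semicontinuous in families, by Blum and Liu \cite{BL}. Hence we obtain

\begin{cor}
For $n$ and $d$ as in Theorem \ref{thm-Main}, the number displayed there is the maximum of $\delta$ over all smooth hypersurfaces of degree $d$ in $\P^{n+1}$.
\end{cor}

\begin{rmk}
Theorem \ref{thm-Main} does not cover every Fano hypersurface. The constant $n_0$ is effective, but the proof gives a very large one. Index one, that is $d=n+1$, is excluded, because the regularity hypothesis below then fails at every point which lies on a line. We also obtain no lower bound for special hypersurfaces, so the K-stability of all smooth Fano hypersurfaces is not settled here.
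\end{rmk}

The proof has two independent parts. The first replaces an arbitrary divisor over $X$ by a system of weights on a tangent space. For $x\in X$, let $g_2,\dots,g_d$ be the Taylor coefficients at $x$ of an equation of $X$, restricted to $T_xX$. The cone $C_i=V(g_2,\dots,g_{i+1})$ is swept out by the lines which meet $X$ at $x$ with multiplicity at least $i+2$. Given a basis of $T_xX$ and weights $w=(w_1,\dots,w_n)$, we define in Section \ref{sect-background} a positive linear combination $\Theta(w)$ of the Chow weights of these cones. We write $A(E)$ for the log discrepancy of a divisor $E$ over $X$, and $S(E)$ for the expected vanishing order of $\cO_X(1)$ along $E$.

\begin{thm}\label{thm-Linear}
Let $X\subseteq\P^{n+1}$ be a smooth hypersurface of degree $2\leq d\leq n+1$. Let $E$ be a prime divisor over $X$ and let $x\in X$ be the image of a general point of $E$. Assume that $g_2,\dots,g_d$ is a regular sequence on $T_xX$. Then there exist a basis of $T_xX$ and $w\in\N^n$ such that
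\[ A(E)=w_1+\dots+w_n \qquad\text{and}\qquad (n+1)S(E)\leq A(E)+\Theta(w).\]
Moreover, the $w_i$ are not all equal unless $E$ is the exceptional divisor of the blow-up of $x$.
\end{thm}

The weights are the elementary divisors of a Jacobian matrix along an arc transverse to $E$, a device familiar from motivic integration \cite{DL}. We compare a basis adapted to $E$ with a basis built from Pukhlikov's hypertangent forms \cite{Puk}, by means of a generalized Wronskian. The non-linear terms of the valuation act triangularly on this Wronskian, and so they can be discarded.

The second part is a stability statement for the cones $C_i$.

\begin{thm}\label{thm-Weights}
Let $n\geq n_0$ and $3\leq d\leq n$. In the space of tuples $(g_2,\dots,g_d)$ of forms on $\C^n$ with $\deg g_j=j$, there is a closed subset of codimension greater than $n$ outside of which the tuple is a regular sequence and
\[\Theta(w)\leq H_d\,\overline w-\frac{1}{1000}\left(\overline w-\min_i w_i\right)\]
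for every basis of $\C^n$ and every $w\in\Z^n$. Here $\overline w=\frac1n\sum_i w_i$.
\end{thm}

\begin{rmk}
For $n=2$ and $d=3$, the expression in Theorem \ref{thm-Main} equals $12/7$. This is the local stability threshold of a cubic surface at a general point \cite{AZ1}. It would be interesting to know the smallest possible value of $n_0$.
\end{rmk}

\noindent{\bf Outline of Paper.} In Section \ref{sect-background}, we recall the definition of the stability threshold and the facts about resultants that we need, and we define $\Theta$.

In Section \ref{sect-linear}, we prove Theorem \ref{thm-Linear}. The main computation is an asymptotic estimate of a determinant by a sequence of resultants.

In Section \ref{sect-weights}, we prove Theorem \ref{thm-Weights}. We show that every cone $C_i$ is semistable up to an error which tends to zero with $n$, and that $C_2$ is stable by a fixed margin which absorbs these errors.

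In the final Section \ref{sect-threshold}, we deduce Theorem \ref{thm-Main}.

\section{Background}\label{sect-background}

\subsection{Notation} We work over $\C$, and $\N$ contains $0$. We let $X=V(f)\subseteq\P^{n+1}$ be a smooth hypersurface of degree $d$, with $n\geq 2$, and we set $R_m=H^0(X,\cO_X(m))$. Thus
\begin{equation}\label{Hilbert}
\sum_m \dim R_m\, T^m=\frac{1-T^d}{(1-T)^{n+2}},\qquad \dim R_m=\frac{d\,m^n}{n!}+O(m^{n-1}).
\end{equation}
We write $\cO=\C[[t]]$ and $K=\C((t))$, and $\nu$ denotes the $t$-adic valuation. For $w\in\Z^n$, we set $|w|=\sum_i w_i$, and $t^w$ is the diagonal matrix with entries $t^{w_i}$.

If $\Omega$ is a finite family of power series with coefficients in $K$, of valuation bounded below, we let $\nu(\Omega)$ be the least valuation of a minor of size $\#\Omega$ of its matrix of coefficients. Multiplying the family by a square matrix $M$ adds $\nu(\det M)$ to $\nu(\Omega)$. Suppose that each member of $\Omega$ is replaced by its part of lowest degree, either in all of the variables or in one fixed variable, and call the result ${\rm in}(\Omega)$. Then
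\begin{equation}\label{initial}
\nu(\Omega)\leq\nu({\rm in}(\Omega)).
\end{equation}
Indeed, a non-zero maximal minor of ${\rm in}(\Omega)$ is block diagonal, and the corresponding minor of $\Omega$ is block triangular with the same diagonal blocks.

\subsection{The stability threshold} Let $E$ be a prime divisor on a smooth birational model $Y\to X$. Its log discrepancy is $A(E)=1+\ord_E(K_{Y/X})$. Choose a basis $\{s_j\}$ of $R_m$ compatible with the filtration by $\ord_E$, and set
\[S(E)=\lim_{m\to\infty}\frac{\sum_j\ord_E(s_j)}{m\dim R_m}.\]
By \cite{BJ}, the limit exists, and since $-K_X=\cO_X(n+2-d)$, we have for $d\leq n+1$
\begin{equation}\label{delta}
\delta(X)=\frac{1}{n+2-d}\,\inf_E\frac{A(E)}{S(E)}.
\end{equation}
We say that $E$ \emph{computes} $\delta(X)$ if it attains the infimum.

\subsection{Resultants} We refer to \cite[Ch.~3]{CLO} for the following facts. Let $q_1,\dots,q_n$ be forms of degrees $e_1,\dots,e_n$ in variables $u_1,\dots,u_n$ over a field. Their resultant is non-zero if and only if they form a regular sequence. In this case the polynomial ring is free of rank $e_1\cdots e_n$ over the subring they generate. The resultant is homogeneous of degree $\prod_{j\neq i}e_j$ in the coefficients of $q_i$, and for a square matrix $M$ we have
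\begin{equation}\label{covariance}
\Res(q\circ M)=\det(M)^{e_1\cdots e_n}\Res(q).
\end{equation}
Let $\rho'$ be the resultant of the restrictions of $q_1,\dots,q_{n-1}$ to $u_n=0$. If $\rho'\neq0$, Poisson's formula states that
\begin{equation}\label{Poisson}
\Res(q)=\pm(\rho')^{e_n}\,{\rm Nm}(q_n/u_n^{e_n}),
\end{equation}
where ${\rm Nm}$ is the determinant of multiplication on the ring of functions of the finite scheme $V(q_1,\dots,q_{n-1})\subseteq\P^{n-1}$.

\subsection{Osculating cones and their Chow weights} We say that affine coordinates $y_1,\dots,y_n,z$ centered at $x\in X$ are \emph{adapted} if the equation of $X$ is
\[F_1+F_2+\dots+F_d,\qquad F_1=z,\]
with $F_j(y,z)$ homogeneous of degree $j$. We set $g_j(y)=F_j(y,0)$, which is a form on $T_xX=\C^n$.

Now let $g_2,\dots,g_d$ be any regular sequence on $\C^n$ with $\deg g_j=j$. For $1\leq i\leq d-1$, let $C_i=V(g_2,\dots,g_{i+1})\subseteq\C^n$. Its Chow form is the polynomial
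\[\Phi_i(P)=\Res(g_2\circ P,\dots,g_{i+1}\circ P)\]
in the entries of an $n\times i$ matrix $P$. It is homogeneous of degree $(i+1)!$ in each column. It is non-zero at $P$ exactly when the columns span an $i$-dimensional space meeting $C_i$ only at the origin.

Given $w\in\Z^n$, give weight $w_a$ to the entries of the $a$th row of $P$. As in Mumford's theory of Chow stability \cite{Mumford}, we consider
\[\tau_i(w)=\frac1{(i+1)!}\cdot\left(\text{least weight of a monomial of }\Phi_i\right).\]
This function is non-decreasing in each $w_a$, and adding $1$ to all of the weights adds $i$ to it. With the convention $\tau_0=0$, we define
\begin{equation}\label{Theta}
\Theta(w)=\sum_{i=1}^{d-1}\frac{\tau_i(w)-\tau_{i-1}(w)}{i}=\sum_{i=1}^{d-1}c_i\,\tau_i(w),
\end{equation}
where $c_i=\frac1{i(i+1)}$ for $i<d-1$ and $c_{d-1}=\frac1{d-1}$. Note that $\sum_i ic_i=H_d$.

\section{Linearization}\label{sect-linear}
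In this section, we prove Theorem \ref{thm-Linear}. We begin with an explicit basis of $R_m$.

Fix adapted coordinates at $x\in X$ and assume that $g_2,\dots,g_d$ is a regular sequence. Set $q_i=g_{i+1}$ for $i<d$, and choose linear forms $q_d,\dots,q_n$ in $y$ so that $q_1,\dots,q_n$ is a regular sequence. Let $B$ be a set of monomials giving a basis of $\C[y]/(q_1,\dots,q_n)$. Define
\[(\zeta_i,e_i,\kappa_i)=\begin{cases}\left(-(F_1+\dots+F_i),\ i+1,\ i\right)& i<d,\\ (q_i,\ 1,\ 1)& i\geq d.\end{cases}\]
Then $\zeta_i$ is a polynomial of degree at most $\kappa_i$. On $X$, the function $z$ is a power series in $y$ of order at least two, and $\zeta_i=F_{i+1}+\dots+F_d$ for $i<d$. Hence the part of lowest degree of $\zeta_i|_X$ is $q_i$, which has degree $e_i$. The ratios $\kappa_i/e_i$ are non-decreasing in $i$, and $\prod_i e_i/\kappa_i=d$.

\begin{lem}\label{lem-Basis}
The polynomials $\zeta^\alpha b$, for $\alpha\in\N^n$ and $b\in B$ with $\kappa\cdot\alpha+\deg b\leq m$, form a basis of $R_m$. If $E_x$ is the exceptional divisor of the blow-up of $x$, then
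\[S(E_x)=\frac{n+H_d}{n+1}.\]
\end{lem}
\begin{proof}
The parts of lowest degree $q^\alpha b$ are linearly independent, so the $\zeta^\alpha b$ are linearly independent on $X$. Their number is the coefficient of $T^m$ in
\[\frac1{1-T}\prod_{i=1}^n\frac{1-T^{e_i}}{(1-T)(1-T^{\kappa_i})}=\frac{1-T^d}{(1-T)^{n+2}}.\]
By \eqref{Hilbert}, they form a basis, and this basis is compatible with $\ord_{E_x}$. Thus $S(E_x)$ is the mean of $e\cdot\alpha$ over the simplex $\{\alpha\geq0,\ \kappa\cdot\alpha\leq1\}$. This mean is $\frac1{n+1}\sum_ie_i/\kappa_i=\frac{n+H_d}{n+1}$.
\end{proof}

The next lemma estimates the determinant of such a family over $K$. Its notation is independent of the above.

\begin{lem}\label{lem-Determinant}
Let $q_1,\dots,q_n\in K[u_1,\dots,u_n]$ be forms of positive degrees $e_i$, such that for every $i$ the resultant
\[\rho_i=\Res\left((q_1,\dots,q_i)|_{u_{i+1}=\dots=u_n=0}\right)\]
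is non-zero. Set $\theta_0=0$ and $\theta_i=\nu(\rho_i)/(e_1\cdots e_i)$. Let $B$ be a set of forms giving a basis of $K[u]/(q)$. Let $\kappa_1,\dots,\kappa_n>0$ be such that $\kappa_i/e_i$ is non-decreasing, and set $D=\prod_ie_i/\kappa_i$. Then the family $\Omega_m=\{q^\alpha b\mid b\in B,\ \kappa\cdot\alpha+\deg b\leq m\}$ satisfies
\[\nu(\Omega_m)\leq\frac{D\,m^{n+1}}{(n+1)!}\sum_{i=1}^n\frac{e_i}{\kappa_i}(\theta_i-\theta_{i-1})+O(m^n)\]
as the real number $m$ tends to infinity.
\end{lem}
\begin{proof}
We first make an observation about error terms. The $q^\alpha b$ form a basis of $K[u]$. Multiplication by each $u_a$ is given, in the basis $B$, by a fixed matrix over $K[q]$. It follows that in degree $k$ the transition matrices between $\{q^\alpha b\}$ and the monomials, in both directions, have entries of valuation at least $-O(k+1)$. By wedging with a basis vector, or contracting with its dual, we see that adding or removing one basis vector of degree $O(m)$ changes $\nu$ of a subfamily by $O(m)$. Hence, changing the inequality which defines $\Omega_m$ by a bounded amount, which affects $O(m^{n-1})$ vectors, changes $\nu(\Omega_m)$ by $O(m^n)$.

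We argue by induction on $n$, the case $n=0$ being trivial. Write $q'=(q_1,\dots,q_{n-1})$, $\kappa'=(\kappa_1,\dots,\kappa_{n-1})$ and $\lambda=\kappa_n/e_n$, and let $N=K[u]/(q')$. For any set $\cC$ of forms giving a $K$-basis of $N$, the products $q'^{\beta}c$, with $c\in\cC$, are a basis of $K[u]$. Let
\[\Omega_m(\cC)=\{q'^{\beta}c\mid c\in\cC,\ \kappa'\cdot\beta+\lambda\deg c\leq m\}.\]
We compare two choices,
\[\cC_1=\{q_n^ab\mid a\in\N,\ b\in B\}\qquad\text{and}\qquad\cC_2=\{u_n^ab'\mid a\in\N,\ b'\in B'\}.\]
Here $B'$ is a set of forms in $u_1,\dots,u_{n-1}$ giving a basis of $N/(u_n)$. The set $\cC_2$ gives a basis of $N$ because $\rho_{n-1}\neq0$. By the observation above, $\nu(\Omega_m)=\nu(\Omega_m(\cC_1))+O(m^n)$.

An element of $\cC_1$ of degree $k$ is a linear combination of products $q'^\gamma c$ of degree $k$ with $c\in\cC_2$. As $\kappa_i\leq\lambda e_i$, each of these satisfies $\kappa'\cdot\gamma+\lambda\deg c\leq\lambda k$. So $\Omega_m(\cC_1)$ is obtained from $\Omega_m(\cC_2)$ by a square matrix, which is block triangular with respect to $\beta$. There is one diagonal block for each pair $(\beta,k)$ with $\kappa'\cdot\beta+\lambda k\leq m$, namely the matrix $M_k$ expressing $\cC_1$ in terms of $\cC_2$ in $N_k$.

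For $k\gg0$, we have $\dim N_k=e_1\cdots e_{n-1}$. Moreover, the two bases of $N_{k+e_n}$ are obtained from those of $N_k$ by multiplying by $q_n$ and by $u_n^{e_n}$, respectively. By \eqref{Poisson}, we get
\[\nu(\det M_{k+e_n})-\nu(\det M_k)=e_1\cdots e_n(\theta_n-\theta_{n-1}),\]
and so $\nu(\det M_k)=k\dim N_k\cdot(\theta_n-\theta_{n-1})+O(1)$. Summing over the $O(m^n)$ pairs $(\beta,k)$ gives
\begin{equation}\label{replace}
\nu(\Omega_m(\cC_1))=\nu(\Omega_m(\cC_2))+\frac{D\,m^{n+1}}{(n+1)!}\cdot\frac{\theta_n-\theta_{n-1}}{\lambda}+O(m^n).
\end{equation}
Here we used that $\Omega_m(\cC_2)$ has $Dm^n/n!+O(m^{n-1})$ members, on which the mean of $k$ is $m/(\lambda(n+1))+O(1)$.

Finally, apply \eqref{initial} to $\Omega_m(\cC_2)$ and the variable $u_n$. Let $\Omega'_\bullet$ be the families in the statement of the lemma for $q'|_{u_n=0}$, $B'$ and $\kappa'$. Using the first observation once more, we get
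\[\nu(\Omega_m(\cC_2))\leq\sum_{0\leq a\leq m/\lambda}\nu(\Omega'_{m-\lambda a})+O(m^n).\]
By the inductive hypothesis, the right hand side is at most
\[\frac{D\,m^{n+1}}{(n+1)!}\sum_{i<n}\frac{e_i}{\kappa_i}(\theta_i-\theta_{i-1})+O(m^n).\]
Together with \eqref{replace}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Linear}]
Let $E\subseteq Y$, with $Y\to X$ birational and $Y$ smooth, and let $\eta\in E$ be the general point which maps to $x$. Choose local coordinates $v_1,\dots,v_n$ at $\eta$ with $E=\{v_1=0\}$, and fix adapted coordinates $(y,z)$ at $x$. As $\eta$ is general, $\det(\partial y/\partial v)$ is a unit times $v_1^{A(E)-1}$. The substitution
\[v_1=t(1+u_1),\qquad v_i=u_i\quad(i\geq2)\]
defines a homomorphism $\psi^*\colon\cO_{X,x}\to\cO[[u_1,\dots,u_n]]$. We view the elements of $R_m$ as polynomials in $(y,z)$. Then
\begin{equation}\label{divisible}
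\psi^*s\in t^{\ord_E(s)}\cO[[u]]\quad\text{for all } s\in R_m.
\end{equation}
The matrix $J=(\partial\psi^*y/\partial u)(0)$ has entries in $\cO$, and $\nu(\det J)=A(E)$. Let $t^w$ be its Smith normal form, so that $w\in\N^n$ and $|w|=A(E)$.

Setting $u=0$ gives a point of $X(\cO)$ which reduces to $x$. Translate $(y,z)$ so that this point is the origin, and then replace $z$ by the linear part of the equation of $X$. This is an affine change of coordinates over $\cO$ which is the identity modulo $t$, and it does not affect $J$. Next, change $y$ and $u$ by elements of ${\rm GL}_n(\cO)$ so that $J=t^w$. The reduction of the new $y$ modulo $t$ determines our basis of $T_xX$. After one more change of $u$, by a general matrix $P\in{\rm GL}_n(\C)$, we have
\[\psi^*y=t^wPu+(\text{terms of degree at least two in }u).\]
None of these changes affects \eqref{divisible}.

Define $F_j$, $g_j$, $q_i$ and $\zeta_i$ in the new coordinates by the same formulas as before, choosing the linear forms $q_d,\dots,q_n$ and the set $B$ over $\C$. These polynomials have coefficients in $\cO$, and they reduce modulo $t$ to the corresponding data at $x$. By Lemma \ref{lem-Basis} and Nakayama's lemma, the $\zeta^\alpha b$ with $\kappa\cdot\alpha+\deg b\leq m$ form an $\cO$-basis of $R_m\otimes\cO$. The part of lowest degree in $u$ of $\psi^*(\zeta^\alpha b)$ is $(q^\alpha b)(t^wPu)$.

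Let $\{s_j\}$ be a basis of $R_m$ compatible with $\ord_E$. Two $\cO$-bases differ by a matrix with unit determinant, so \eqref{divisible} and \eqref{initial} give
\begin{equation}\label{Wronskian}
\sum_j\ord_E(s_j)\leq\nu(\{\psi^*s_j\})=\nu(\{\psi^*(\zeta^\alpha b)\})\leq\nu(\{(q^\alpha b)(t^wPu)\}).
\end{equation}

We apply Lemma \ref{lem-Determinant} to the forms $q_i(t^wPu)$, with $D=d$. The resultant of $q_1,\dots,q_n$ is a unit of $\cO$. Hence all of the $\rho_i$ are non-zero for general $P$, and $\theta_n=|w|$ by \eqref{covariance}. For $i<d$, we have $\rho_i=\widetilde\Phi_i(t^wP_i)$, where $P_i$ consists of the first $i$ columns of $P$, and $\widetilde\Phi_i$ is a polynomial over $\cO$ which reduces to $\Phi_i$. A monomial of least weight in $\Phi_i$ therefore occurs in $\widetilde\Phi_i(t^wP_i)$ with a coefficient of valuation exactly $(i+1)!\,\tau_i(w)$. As $P$ is general, we get $\theta_i\leq\tau_i(w)$.

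Dividing \eqref{Wronskian} by $d\,m^{n+1}/(n+1)!$ and letting $m\to\infty$, we conclude that
\[(n+1)S(E)\leq\sum_{i=1}^n\frac{e_i}{\kappa_i}(\theta_i-\theta_{i-1})=\theta_n+\sum_{i=1}^{d-1}c_i\theta_i\leq A(E)+\Theta(w).\]

For the last claim, assume that $w_i=a$ for all $i$, so that $A(E)=na$ and $a>0$. Then $J\equiv0$ modulo $t$, so the map $E\to X$ has zero differential at $\eta$, and hence it is constant. Let $a'=\ord_E(\mathfrak m_x)=\min_i\ord_E(y_i)$, in the original coordinates. The first column of $J$ is $v_1\partial y/\partial v_1$, evaluated at $(t,0,\dots,0)$. As $\eta$ is general, it has an entry of valuation $a'$, and so $a\leq a'$. On the other hand, $A(E)-na'$ is the log discrepancy of $E$ with respect to the pair $({\rm Bl}_xX,E_x)$. This is positive unless $E=E_x$, which finishes the proof.
\end{proof}

\section{Results on Chow weights}\label{sect-weights}
In this section, $3\leq d\leq n$ and $s=\lceil3n^{2/3}\rceil$. The phrase ``for large $n$'' and the symbol $o(1)$ are always uniform in $d$, in the forms $g_j$ and in the weights. We consider the following conditions on $(g_2,\dots,g_d)$, all of which are invariant under ${\rm GL}_n(\C)$.
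\begin{enumerate}
\item[(G1)] The sequence $g_2,\dots,g_d$ is regular.
\item[(G2)] The quadric $g_2$ has rank at least $n-s$.
\item[(G3)] For every linear subspace $L\subseteq\C^n$, every non-zero quadratic form $Q$ on $L$, and every $l$ with $2\leq l\leq\min\{d-1,\dim L-s\}$, the sequence $Q,g_3|_L,\dots,g_{l+1}|_L$ is regular.
\item[(G4)] For every non-zero $v\in\C^n$ and every $c\in\C$, the quadric $\partial_vg_3-cg_2$ has rank greater than $n/2$.
\end{enumerate}

\begin{lem}\label{lem-Generic}
For large $n$, conditions {\rm (G1)--(G4)} hold outside of a closed subset of codimension greater than $n$.
\end{lem}
\begin{proof}
We count conditions as in \cite{Puk}. By Noether normalization, vanishing on a given irreducible cone of dimension $p$ imposes at least $\binom{j+p-1}{j}$ linear conditions on forms of degree $j$.

If (G1) fails first at $g_j$, then $g_j$ vanishes on a component of $V(g_2,\dots,g_{j-1})$, which has dimension $n-j+2$. This imposes at least $\binom{n+1}{j}\geq n+1$ conditions, because $2\leq j\leq n$.

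For (G3), the pairs $(L,Q)$ vary in a family of dimension at most $n^2$. If the sequence for a given pair fails first at $g_{l+1}$, then this form vanishes on a cone of dimension $\dim L-l+1\geq s+1$. This imposes at least $\binom{s+3}{3}\geq4n^2$ conditions.

Quadrics of corank at least $k$ have codimension $\binom{k+1}{2}$. This settles (G2). For fixed $(v,c)$, the map $g_3\mapsto\partial_vg_3$ is surjective, so the failure of (G4) has codimension at least $n^2/8-(n+1)$.
\end{proof}

From now on, we assume (G1)--(G4). Fix a basis $\epsilon_1,\dots,\epsilon_n$ of $\C^n$ and integer weights
\[0=w_1\leq w_2\leq\dots\leq w_n.\]
We write $L_k$ for the span of $\epsilon_1,\dots,\epsilon_k$.

\begin{prop}\label{prop-Almost}
For large $n$ and all $1\leq i\leq d-1$, we have $\displaystyle\tau_i(w)\leq\frac{i\,|w|}{n-s-1}$.
\end{prop}
\begin{proof}
The number $2\tau_1(w)$ is the least weight of a monomial of $g_2$. If $g_2$ has rank $\rho$, then its symmetric matrix has a non-zero principal minor of size $\rho$. Considering a non-zero term of this minor gives $2\rho\,\tau_1(w)\leq2|w|$. By (G2), this proves the case $i=1$. Note that this argument applies to any non-negative weights.

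Let $i\geq2$, and let $\gamma(k)$ be the codimension of $C_i\cap L_k$ in $L_k$. This is non-decreasing in $k$, and $\gamma(n)=i$. For $1\leq l\leq i$, let $m_l$ be the least $k$ with $\gamma(k)\geq l$. Choose general vectors $v_l\in L_{m_l}$, in order of increasing $l$. For dimension reasons, $v_l$ avoids $(C_i\cap L_{m_l})+\langle v_1,\dots,v_{l-1}\rangle$. Hence $v_1,\dots,v_i$ are independent and their span meets $C_i$ only at the origin, so that $\Phi_i(v_1,\dots,v_i)\neq0$. Setting $w_0=0$, we obtain
\[\tau_i(w)\leq\sum_{l=1}^iw_{m_l}=\sum_{k=0}^{n-1}(w_{k+1}-w_k)(i-\gamma(k)).\]
As $|w|=\sum_k(w_{k+1}-w_k)(n-k)$, it suffices to show that
\begin{equation}\label{codim}
i-\gamma(k)\leq i\,\frac{n-k}{n-s-1}.
\end{equation}

This is clear if $k\leq s+1$. It also holds if $i\geq n-s-1$, because (G1) gives $i-\gamma(k)\leq n-k$. So assume that $k>s+1$ and $i<n-s-1$. By (G3), we have $\gamma(k)\geq\min\{i,k-s\}-1$, and $\gamma(k)\geq\min\{i,k-s\}$ if $g_2|_{L_k}\neq0$.

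If $k-s\leq i$, then
\[i-\gamma(k)\leq i-(k-s-1)\leq i\left(1-\frac{k-s-1}{n-s-1}\right),\]
which is \eqref{codim}. If $k-s>i$, then $i-\gamma(k)\leq1$, with equality only if $g_2$ vanishes on $L_k$. In that case $k\leq(n+s)/2$ by (G2), and so the right hand side of \eqref{codim} is at least $i/2\geq1$.
\end{proof}

For the cone $C_2=V(g_2,g_3)$, we can do strictly better.

\begin{prop}\label{prop-Gain}
For large $n$, we have $\tau_2(w)\leq1.99\,\overline w$.
\end{prop}
\begin{proof}
Let $k=\lceil3n/4\rceil$, $a=w_{s+2}$ and $b=w_k$. We prove two bounds,
\begin{equation}\label{twoBounds}
\tau_2(w)\leq(1+o(1))\,\overline w+a\qquad\text{and}\qquad\tau_2(w)\leq\tfrac{11}{6}\,b.
\end{equation}

For the first, set $w'_j=\max\{w_j,a\}$. As $a\leq|w|/(n-s-1)$, we have $|w'|\leq(1+o(1))|w|$. Let $L$ be the span of those $\epsilon_j$ with $w'_j=a$, so that $\dim L\geq s+2$. By (G3) with $l=2$, the cubic $g_3|_L$ is coprime to every non-zero quadric on $L$. Hence it is non-zero and irreducible. It is the part of $g_3$ of least $w'$-weight, namely $3a$. Being an irreducible cubic, it is coprime to the part of $g_2$ of least weight, which has weight $2\tau_1(w')$. So the Chow form of these two parts is non-zero, and it is the part of least weight of $\Phi_2$. Its weight is $3\cdot2\tau_1(w')+2\cdot3a$. Thus
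\[\tau_2(w)\leq\tau_2(w')=\tau_1(w')+a\leq\frac{|w'|}{n-s}+a,\]
which is the first bound.

For the second, we work on $L=L_k$. By (G2), the quadric $g_2|_L$ has rank at least $n/2-s\geq5$, so that $\C[L]/(g_2)$ is a unique factorization domain. The class of $g_3$ in this ring is prime. Indeed, otherwise $g_3|_L=\ell Q+\ell'g_2|_L$ for some linear forms $\ell,\ell'$ and some quadric $Q$. Then $g_3$ vanishes on a subspace of dimension at least $k-2\geq s+2$, contrary to (G3). Hence $(g_2,g_3)\subseteq\C[L]$ is a prime ideal of height two, and it is the ideal of $Z=C_2\cap L$.

Assume toward contradiction that $\Phi_2|_{L\times L}$ does not involve the first row of $P$. A vector $v\in L$ lies in $Z$ if and only if $\Phi_2(v,v')=0$ for all $v'\in L$. So $Z$ is invariant under translation by $\C\epsilon_1$, and its ideal is stable under $\partial_{\epsilon_1}$. Then $\partial_{\epsilon_1}g_3-cg_2$ vanishes on $L$ for some $c\in\C$. This quadric has rank at most $2(n-k)\leq n/2$, contrary to (G4).

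Therefore $\Phi_2$, which has total degree $12$, has a monomial involving only the first $k$ rows and divisible by an entry of the first row. As $w_1=0$, its weight is at most $11b$. This proves the second bound.

If $a\leq0.98\,\overline w$, the proposition follows from the first bound in \eqref{twoBounds}. Otherwise, the inequality $\overline w\geq(\frac34-o(1))a+\frac14b$ gives $b\leq(1.06+o(1))\overline w$. The proposition then follows from the second bound, as $\frac{11}{6}\cdot1.06<1.95$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Weights}]
By Lemma \ref{lem-Generic}, we may assume (G1)--(G4). Adding $1$ to all of the weights adds $H_d$ to both sides of the desired inequality. So, after reordering the basis, we may assume that $0=w_1\leq\dots\leq w_n$.

As $d\geq3$, we have $c_2\geq1/6$. Using Proposition \ref{prop-Gain} for $i=2$ and Proposition \ref{prop-Almost} for the other terms of \eqref{Theta}, we get
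\[\Theta(w)\leq H_d\,\overline w\cdot\frac{n}{n-s-1}-\frac{\overline w}{600}.\]
Since $H_d\leq1+\log n$, the error $H_d(s+1)/(n-s-1)$ is $O(n^{-1/3}\log n)$. It is less than $\frac1{600}-\frac1{1000}$ for large $n$, proving the claim.
\end{proof}

\section{Results on stability thresholds}\label{sect-threshold}
We take $n_0$ as in Theorem \ref{thm-Weights}, and we assume that $n\geq n_0$ and $3\leq d\leq n$.

\begin{lem}\label{lem-AllPoints}
If $X$ is general, then at every point of $X$ there are adapted coordinates for which $(g_2,\dots,g_d)$ satisfies the conclusion of Theorem \ref{thm-Weights}.
\end{lem}
\begin{proof}
The flags $(x,\Pi)$, where $x$ is a point of a hyperplane $\Pi\subseteq\P^{n+1}$, form a variety of dimension $2n+1$. Cover it by finitely many open sets, over each of which we can choose algebraically varying affine coordinates $(y,z)$ centered at $x$ with $\Pi=\{z=0\}$.

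Fix a flag. The equations which vanish at $x$, and whose linear part is a multiple of $z$, form a linear subspace of codimension $n+1$. This subspace maps linearly onto the space of tuples $(g_2,\dots,g_d)$. So the equations in it whose tuple lies in the exceptional subset of Theorem \ref{thm-Weights} have codimension at least $2n+2$ among all equations. The union of these loci over all flags is therefore not dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Main}]
Let $X$ be smooth and as in Lemma \ref{lem-AllPoints}, and let $E$ be a prime divisor over $X$. We apply Theorem \ref{thm-Linear}, in the adapted coordinates given by that lemma. This produces $w\in\N^n$ with $\overline w=A(E)/n$. By Theorem \ref{thm-Weights},
\[(n+1)S(E)\leq\frac{n+H_d}{n}\,A(E)-\frac1{1000}\left(\overline w-\min_iw_i\right).\]
Hence
\[\frac{A(E)}{S(E)}\geq\frac{n(n+1)}{n+H_d}.\]
If equality holds, then all of the $w_i$ are equal, and so $E=E_x$ for some $x\in X$ by the last claim of Theorem \ref{thm-Linear}.

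Conversely, for every $x\in X$ we have $A(E_x)=n$, and $S(E_x)=(n+H_d)/(n+1)$ by Lemma \ref{lem-Basis}. So equality holds for $E_x$, and the theorem follows from \eqref{delta}.
\end{proof}

\end{document}
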